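\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbf{P}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\bxi}{\boldsymbol{\xi}}
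\newcommand{\M}{\mathfrak{M}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[Rational points on singular hypersurfaces]{Lower bounds and weak approximation for singular hypersurfaces of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^{n-1}_\QQ$ be a geometrically integral hypersurface defined by a form $F$ of degree $d$. Call a form short if it is a polynomial in $O_d(1)$ forms of degree less than $d/2$. We show that $X$ has $\gg B^{n-d}$ rational points of height at most $B$, provided that it has a smooth real point and that $F$ is not the sum of a short form and five reducible forms. With two in place of five, we obtain the Hasse principle and weak approximation for the smooth locus. The singular locus of $X$ may have any codimension. We also show that the Brauer--Manin obstruction is the only one for quartic hypersurfaces of large dimension with finite automorphism group.
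\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F\in\ZZ[x_1,\ldots,x_n]$ be a form of degree $d\geq3$, assumed throughout to be irreducible over $\CC$. Let $X\subset\PP^{n-1}_\QQ$ be the hypersurface $F=0$, and let $X^\sm$ be its smooth locus. For $\Omega\subset X(\RR)$ we write $N(\Omega,B)$ for the number of rational points in $\Omega$ of naive height at most $B$, and we put $N(X,B)=N(X(\RR),B)$. We say that $X$ satisfies \emph{weak approximation} if $X^\sm(\QQ)$ is dense in $\prod_\nu X^\sm(\QQ_\nu)$, the product being over all places. This includes the Hasse principle for $X^\sm$. This article asks when weak approximation holds, and when $N(X,B)$ is at least of the expected order $B^{n-d}$.

The classical answer involves the \emph{Birch rank} $b(F)$, the codimension in $\CC^n$ of the locus $\nabla F=\mathbf0$. Birch~\cite{Bi} proved that
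\begin{equation}\label{eq:asymp}
N(X,B)=c_XB^{n-d}+O(B^{n-d-\ve})
\end{equation}
for some $\ve>0$ when $b(F)>(d-1)2^d$, where $c_X$ is a product of local densities. The hypothesis has been weakened by Browning and Heath-Brown~\cite{BHB09} and Marmon and Vishe~\cite{MV} for quartics, and by Browning and Prendiville~\cite{BP} and Diao and Wurzinger~\cite{DW} in higher degree. Schmidt~\cite{Sc} obtained~\eqref{eq:asymp} when the \emph{$h$-invariant} $h(F)$ is large in terms of $d$. This is the least number of products of two rational forms of positive degree whose sum is $F$. The two hypotheses are of the same nature, since $b(F)\leq2h(F)$ and, by a theorem of Baily and Lampert~\cite{BL},
\begin{equation}\label{eq:BL}
h(g)\ll_d b(g)\quad\text{for every rational form $g$ with $2\leq\deg g\leq d$.}
\end{equation}
So all these results need the singular locus to have large codimension.

For cubic forms no such hypothesis is needed. Bonolis, Browning, Glas and Wang~\cite{BBGW} have shown that $X(\QQ)\neq\emptyset$ once $n\geq10$. If $X$ is not a cone, Swarbrick Jones~\cite{SJ} proved weak approximation for $n\geq19$, and Kumaraswamy and Rome~\cite{KR} proved the bound $N(X,B)\gg B^{n-9}$ conjectured by Wooley for $n\geq39$. Outside a special family, their exponent tends to $n-7$ as $n$ grows.

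We know of no comparable results for $d\geq4$. In odd degree Schmidt~\cite{Sc} has $N(X,B)\gg B^{n-O_d(1)}$ for every $F$, but when $h(F)$ is small his points lie on a proper subvariety. Moreover, it is no longer enough to exclude cones. Let $H$ be a non-singular form of degree $\lfloor d/2\rfloor$ in any number of variables other than $y_1,y_2$, and take
\begin{equation}\label{eq:ex1}
F=H^2-y_1^d-y_2^d\qquad\text{or}\qquad F=y_1H^2-y_1^d-y_2^d,
\end{equation}
according as $d$ is even or odd. Then $X$ dominates the curve $t^2=1+s^d$. By theorems of Fermat and Faltings, $X(\QQ)$ is not Zariski dense when $d\geq4$. Similarly, for even $d$ and suitable forms $H_1,H_2$ in separate variables, the form
\begin{equation}\label{eq:ex2}
F=H_1^2+H_2^2-y_2^{d-4}(y_1^2-2y_2^2)(3y_2^2-y_1^2)
\end{equation}
inherits from Iskovskikh's surface~\cite{Is} a failure of the Hasse principle on $X^\sm$.

These examples are built from a few forms of degree at most $d/2$. We will show that every failure of weak approximation is of this kind. Call a form of degree $d$ \emph{$k$-short} if it is a polynomial over $\QQ$ in $k$ rational forms of degree less than $d/2$, and put
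\[
h_k(F)=\min\{h(F-R):R\text{ is $k$-short}\}.
\]
Thus $h(F)-k\leq h_k(F)\leq h(F)$. There is an integer $k_0=k_0(d)$ for which the following four theorems hold.

\begin{theorem}\label{thm:lower}
Suppose that $h_{k_0}(F)\geq6$, or that $d$ is odd and $h_{k_0}(F)\geq2$. Then for every open set $\Omega\subset X(\RR)$ containing a smooth point, we have
\[
N(\Omega,B)\gg B^{n-d}\qquad(B\to\infty).
\]
\end{theorem}

As $\Omega$ is arbitrary, the bound survives the removal of any proper closed subvariety. The numbers $6$ and $2$ do not depend on the degree. For $d=3$ the hypothesis says that $F$ is not of the shape $\ell Q+R(\ell_1,\ldots,\ell_{k_0})$ with $\ell,\ell_i$ linear.

\begin{theorem}\label{thm:wa}
If $h_{k_0}(F)\geq3$, then $X$ satisfies weak approximation. If $d$ is odd and $F$ is not $k_0$-short, then $X$ satisfies weak approximation and $X(\QQ)$ is Zariski dense.
\end{theorem}

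By~\eqref{eq:ex1} and~\eqref{eq:ex2}, short forms must be excluded in each odd degree $d\geq5$, and sums of a short form and two squares must be excluded in each even degree.

The next result shows that Birch's hypothesis may be imposed on a derivative of $F$ rather than on $F$ itself. For $\bxi\in\CC^n$ write $\partial_{\bxi}=\bxi\cdot\nabla$. Let $\delta(F)$ be the codimension of the closed set
\begin{equation}\label{eq:D}
\{\bxi\in\CC^n: b(\partial_{\bxi}^jF)\leq dk_0\text{ for all }0\leq j<d/2\},
\end{equation}
with $\delta(F)=\infty$ if this set is empty.

\begin{theorem}\label{thm:polar}
\begin{enumerate}
\item If $\delta(F)\geq1$, then $X$ satisfies weak approximation.
\item If $\delta(F)\geq2$, then the conclusion of Theorem~\ref{thm:lower} holds.
\item If $\delta(F)\geq\frac32d^2$, then the asymptotic formula~\eqref{eq:asymp} holds, and $c_X>0$ if $X$ has a smooth real point.
\end{enumerate}
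\end{theorem}

For example, take $F=y_1^aH_1+\cdots+y_t^aH_t$ with $2\leq a<d/2$, where all non-trivial combinations of the $H_i$ have very large Birch rank. Then $\delta(F)\geq t$ while $b(F)\leq t$. Thus (2) applies to some hypersurfaces that are singular in codimension one, and (3) to some whose Birch rank is only quadratic in $d$.

In degrees four and five we can say more. A smooth geometrically integral variety $V$ is said to satisfy (BM) if $V(\QQ)$ is dense in the set of points of $\prod_\nu V(\QQ_\nu)$ orthogonal to the unramified Brauer group $\Br_{\rm nr}(V)$.

\begin{theorem}\label{thm:45}
\begin{enumerate}
\item Let $d=4$. Then $X^\sm$ satisfies {\rm(BM)}, unless $F=cQ^2+R(\ell_1,\ldots,\ell_{k_0})$ with $c\in\QQ$, a rational quadratic form $Q$ and rational linear forms $\ell_i$.
\item Let $d=5$. Then $X$ satisfies weak approximation and $X(\QQ)$ is Zariski dense, unless $F$ is a polynomial in $k_0$ linear and four quadratic rational forms.
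\end{enumerate}
In particular, {\rm(BM)} holds for every geometrically integral quartic with $n\geq k_0+2$ and finitely many projective automorphisms.
\end{theorem}

These results have two limitations. The constant $k_0$ comes from an iterated regularisation and is enormous, so we do not improve on the numerical thresholds quoted above. We also do not reach the exponent $n-d$ for forms such as $A(\ell_1,\ldots,\ell_k)H+R(\ell_1,\ldots,\ell_k)$. There our method leads to counting integer vectors $\y$ with $A(\y)\mid R(\y)$, which we cannot do in general.

\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\ZZ$, and $|\x|$ for the maximum norm. Boxes have sides parallel to the axes. Implied constants may depend on the forms and on any fixed boxes, moduli and neighbourhoods. The parameter $P$ is large in terms of the same data.

\section{Overview of the proof}\label{sec:overview}

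\subsection{The fibration}
Watson~\cite{Wa}, Swarbrick Jones~\cite{SJ} and Kumaraswamy and Rome~\cite{KR} study a cubic by fixing the values of some linear forms. We fix the values of forms of all degrees, chosen so that the circle method applies uniformly to the fibres.

\begin{definition}
A system of $k$ rational forms of degrees between $1$ and $d$ is \emph{regular} if its linear members are linearly independent and, for each $e\geq2$, every non-trivial rational combination of its members of degree $e$ has Birch rank at least $\Psi(k)$. Here $\Psi$ is an increasing function, depending only on $d$, that is fixed at the end of \S\ref{sec:weyl}.
\end{definition}

Passing to a regular system is an idea of Schmidt~\cite{Sc}. The version we need, in which $F$ is a polynomial in the new forms, is familiar from work of Green and Tao~\cite{GT}, Cook and Magyar~\cite{CM}, and Ananyan and Hochster~\cite{AH}. Our starting point is that members of degree greater than $d/2$ can only occur linearly in this polynomial. Instead of setting them to zero, we solve for them.

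\begin{proposition}\label{prop:normal}
There is $k_0=k_0(d)$ with the following property. After multiplying $F$ by a non-zero integer, we have $F=G(\f)$, where $\f=(f_1,\ldots,f_k)$ is a regular system of $k\leq k_0$ integral forms and
\begin{equation}\label{eq:G}
G(\y,\z,\s)=\sum_{i=1}^tA_i(\y)s_i+\sum_{j=1}^{\rho}c_jz_j^2+R(\y)
\end{equation}
has integer coefficients, with all $A_i\neq0$ and all $c_j\neq0$. If each variable is weighted by the degree of the corresponding form, then $G$ is homogeneous of degree $d$, the $y_i$ have weight less than $d/2$, the $z_j$ have weight $d/2$, and $s_i$ has weight $d-a_i\geq d/2$. Either $k=1$ and $G=s_1$, or all $a_i\geq1$. The linear members of $\f$ extend to a $\ZZ$-basis of the integral linear forms.
\end{proposition}

Note that $\rho=0$ when $d$ is odd. Put $e_i=\deg f_i$ and $D=\sum e_i$, and write $\lambda\cdot\w=(\lambda^{e_1}w_1,\ldots,\lambda^{e_k}w_k)$. Let
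\[
\pi:\AA^n\to\AA^k,\qquad\x\mapsto\f(\x).
\]
The affine cone $Z$ over $X$ is $\pi^{-1}(Y)$, where $Y$ is the hypersurface $G=0$. Since $F$ is irreducible over $\CC$, so is $G$. We call $\x$ \emph{good} if the Jacobian matrix of $\f$ has rank $k$ at $\x$. The fibres of $\pi$ are described by the following result, proved in Section~\ref{sec:fibres}.

\begin{theorem}\label{thm:fibres}
Let $\f$ be a regular system of integral forms, not all linear, whose linear members are coordinate functions. Alternatively, let $\f$ be a single non-singular integral quadratic form in $n\geq5$ variables.
\begin{enumerate}
\item For every prime $p$, the system $\f$ has a good zero in $\ZZ_p^n$.
\item The number of $\x\in\ZZ^n$ with $|\x|\leq P$ and $\f(\x)=\w$ is $O(P^{n-D})$, uniformly in $\w$ and $P\geq1$.
\item Let $S$ be a sufficiently large finite set of places containing $\infty$. For $\nu\in S$ let $\x_\nu\in\QQ_\nu^n$ be good, and integral if $\nu\neq\infty$, and let $U_\nu$ be a neighbourhood of $\x_\nu$. Then there are open neighbourhoods $V_\nu$ of $\f(\x_\nu)$ such that
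\[
\#\{\x\in\ZZ^n\cap PU_\infty:\f(\x)=\w,\ \x\in U_p\ (p\in S)\}\gg P^{n-D},
\]
uniformly for $\w\in\ZZ^k\cap P\cdot V_\infty$ with $\w\in V_p$ for all primes $p\in S$.
\end{enumerate}
\end{theorem}

This transfers our problems to $Y$. In the notation of~\eqref{eq:G}, we will prove the following three theorems. For the first two we may change coordinates, and so assume that the linear members of $\f$ are coordinate functions.

\begin{theorem}\label{thm:A}
If $t\geq1$ or $\rho\geq3$, then $X$ satisfies weak approximation. If $t\geq1$ and $d$ is odd, then $X(\QQ)$ is Zariski dense.
\end{theorem}

\begin{theorem}\label{thm:B}
Suppose that $\rho\geq5$, or that $t\geq1$ and $A_1,\ldots,A_t$ have no non-constant common factor. Then $N(\Omega,B)\gg B^{n-d}$ for every open $\Omega\subset X(\RR)$ containing a smooth point.
\end{theorem}

Write $A_i(\x)$ for the form of degree $a_i$ obtained by substituting $\f(\x)$ into $A_i$, and put
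\[
W=\{\x\in\CC^n:A_i(\x)=0\text{ for all $i$ with }a_i<d/2\}.
\]

\begin{theorem}\label{thm:C}
If $W$ is empty or has codimension at least $\frac32d^2$, then~\eqref{eq:asymp} holds.
\end{theorem}

\subsection{Deduction of Theorems~\ref{thm:lower}--\ref{thm:polar}}
The last term of~\eqref{eq:G} gives a $k_0$-short form. Hence $h_{k_0}(F)\leq\rho$ if $t=0$, and $h_{k_0}(F)\leq\rho+1$ if the $A_i$ have a non-constant common factor. Theorems~\ref{thm:lower} and~\ref{thm:wa} therefore follow from Theorems~\ref{thm:B} and~\ref{thm:A}.

For Theorem~\ref{thm:polar} we show that $W$ lies in the set~\eqref{eq:D}. Let $\bxi\in W$ and $j<d/2$. Let $\mathfrak a$ be the ideal generated by the non-constant forms among the $\partial_{\bxi}^{\mu}f_i$ with $\mu\geq0$. There are at most $dk_0$ of these. We have
\begin{equation}\label{eq:long}
F=\sum_{a_i<d/2}A_i(\x)H_i(\x)+R'(\x),
\end{equation}
where the $H_i$ are the members of $\f$ of degree greater than $d/2$, and $R'$ is a polynomial in the other members.

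The form $\partial^j_{\bxi}R'$ has degree greater than $d/2$ and is a polynomial in generators of $\mathfrak a$ of degree at most $d/2$. So it lies in $\mathfrak a^2$. In the Leibniz expansion of $\partial_{\bxi}^j(A_iH_i)$, each term lies in $\mathfrak a^2$ except possibly the one containing the constant $\partial_{\bxi}^{a_i}A_i$. That constant is $a_i!A_i(\bxi)=0$. Thus $\partial^j_{\bxi}F\in\mathfrak a^2$, and $b(\partial^j_{\bxi}F)\leq dk_0$.

It follows that $W$ has codimension at least $\delta(F)$. If $\delta(F)\geq1$ then $t\geq1$, and if $\delta(F)\geq2$ then the $A_i$ have no common factor. So Theorem~\ref{thm:polar} follows from Theorems~\ref{thm:A}--\ref{thm:C}, the positivity of $c_X$ being a consequence of part (2).

\section{Preliminaries}

\subsection{Regular systems}
Birch rank is subadditive, because the singular locus of a sum contains the intersection of the singular loci, and these are cones.

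\begin{lemma}\label{lem:jac}
Let $\f$ be regular, with non-linear members $g_1,\ldots,g_r$, and suppose that $\Psi(k)\geq k(K+3k)$. Then the Jacobian matrix of $g_1,\ldots,g_r$ has rank $r$ outside a cone of codimension at least $K$. The same holds for the restrictions of the $g_i$ to the common kernel of the linear members of $\f$.
\end{lemma}

\begin{proof}
Suppose that a non-trivial complex combination of the members of some degree has Birch rank $b$. The span of the $\mathrm{Aut}(\CC)$-conjugates of its coefficient vector is defined over $\QQ$. It therefore contains a non-zero rational vector, which is a combination of at most $k$ conjugates. By subadditivity $kb\geq\Psi(k)$, so $b\geq K+3k$. Restriction to the kernel of the linear members changes a form by a sum of at most $k$ products, and so leaves its rank at least $K+k$.

In either setting, fix $[\lambda_1:\cdots:\lambda_r]\in\PP^{r-1}(\CC)$ and let $g$ be the homogeneous part of highest degree in $\sum\lambda_ig_i$. The points at infinity of the variety $\sum\lambda_i\nabla g_i=\mathbf0$ satisfy $\nabla g=\mathbf0$. So this variety has codimension at least $K+k$. The union of these varieties over $\PP^{r-1}$ has codimension at least $K$. It is a cone, since each row of the Jacobian is homogeneous.
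\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Start from the list $(F)$. If the linear members of the current list are dependent, delete a redundant one. Suppose that the list has $k$ members, and that a non-trivial rational combination $g$ of those of some degree $e\geq2$ has $b(g)<\Psi(k)+k$. By~\eqref{eq:BL}, $g$ is a sum of $O_d(\Psi(k)+k)$ products of forms of lower degree. Delete one member that occurs in $g$, and add these factors to the list.

Throughout, $F$ remains a polynomial in the list. If $r_e$ is the number of members of degree $e$, then $(r_d,\ldots,r_1)$ decreases lexicographically at each step, and each such vector has finitely many possible successors. By K\"onig's lemma the process ends with a list of length bounded in terms of $d$. Unless no step was taken, all members have degree less than $d$.

Write $F=G(\f)$ with $G$ weighted homogeneous. A monomial of $G$ that is non-linear in the variables of weight at least $d/2$ must be a product of two variables of weight $d/2$. Diagonalise the quadratic form made up of these monomials, and complete the squares. This gives~\eqref{eq:G}.

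In doing so we have made a linear change among the members of degree $d/2$, and added to them polynomials in the members of lower degree. Any combination of the added forms has Birch rank at most $k$, so the system is regular. Finally, discard each $s_i$ with $A_i=0$, replace the linear members by a basis of the integral forms in their span, and clear denominators.
\end{proof}

\subsection{Exponential sums}\label{sec:weyl}
We use Birch's form of Weyl's inequality \cite[Lemmas~2.1, 2.5 and~3.3]{Bi}. The polynomial $\phi$ and the position of the box play no role, since they disappear on differencing.

\begin{lemma}[Birch]\label{lem:birch}
Let $g_1,\ldots,g_r$ be integral forms of the same degree $e\geq2$ in $m$ variables, whose Jacobian has rank $r$ outside a set of codimension at least $K$. Fix $0<\theta\leq1$ and $\ve>0$. Let $\al\in\RR^r$, let $\phi$ be a real polynomial of degree less than $e$, and let $\mathcal C$ be a box with sides at most $L$. Then either
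\[
\sum_{\bt\in\ZZ^m\cap\mathcal C}e(\al\cdot\g(\bt)+\phi(\bt))\ll L^{m-2^{1-e}K\theta+\ve},
\]
or there is a positive integer $q\ll L^{r(e-1)\theta}$ with $\|q\alpha_i\|\ll L^{r(e-1)\theta-e}$ for all $i$.
\end{lemma}

Now let $g_1,\ldots,g_r$ be integral forms in $(\uu,\vv)\in\AA^l\times\AA^m$, where $l=0$ is allowed. When discussing such a system we write $e_i=\deg g_i$, and we assume that $2\leq e_i\leq d$. Fix a box $\mathcal B\subset\RR^m$, a modulus $M$ and a vector $\bb\in\ZZ^m$. For $\uu\in\ZZ^l$ with $|\uu|\ll P$, put
\[
S(\al)=\sum_{\substack{\vv\in\ZZ^m\cap P\mathcal B\\ \vv\equiv\bb\bmod M}}e(\al\cdot\g(\uu,\vv)).
\]
Let $\M(Q)$ be the set of $\al\in(\RR/\ZZ)^r$ for which some positive integer $q\leq Q$ satisfies $\|q\alpha_i\|\leq QP^{-e_i}$ for all $i$. We treat the degrees one at a time, as in~\cite{Sc} and~\cite{BHB17}.

\begin{lemma}\label{lem:weyl}
Let $r\leq k$, and put $\eta=1/(100k)$ and $\tau=(k+2)d$. Suppose that the Jacobian of the forms $g_i(\mathbf0,\vv)$ has rank $r$ outside a set of codimension at least $K$, where $K$ is large in terms of $k$ and $d$. Then $|S(\al)|\leq P^{m-\tau}$ for all $\al\notin\M(P^\eta)$. The same bound holds if an arbitrary real linear form in $\vv$ is added to the phase.
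\end{lemma}

\begin{proof}
Put $\theta=2^{d+1}\tau/K$. Define $\eta_d=0$ and $\eta_{e-1}=2d\eta_e+2kd\theta$. We take $K$ so large that $\eta_1\leq\eta$. Assume that $|S(\al)|>P^{m-\tau}$. We show, by downward induction on $e$, that there is $q\leq P^{\eta_e}$ with
\[
\|q\alpha_i\|\leq P^{\eta_e-e_i}\quad\text{whenever }e_i>e.
\]
The case $e=d$ is trivial, and the case $e=1$ is the lemma.

Suppose that the claim holds for some $e\geq2$. If no $g_i$ has degree $e$, it holds for $e-1$ too. Otherwise put $L=P^{1-2\eta_e}\geq P^{1/2}$. Split the range of summation into $O((P/L)^m)$ pieces $\vv=\vv_0+Mq\bt$, where $\bt$ runs over a box with sides at most $L$.

For $e_i>e$ write $\alpha_i=n_i/q+\beta_i$, with $n_i\in\ZZ$ and $|\beta_i|\leq P^{\eta_e-e_i}$. On each piece $n_ig_i/q$ is constant modulo $1$. The derivatives of $\beta_ig_i$ of order $j\geq1$ in $\bt$ are $O(P^{\eta_e}(q/P)^j)=O(L^{-j})$. Partial summation therefore removes these terms at the cost of a bounded factor.

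We obtain a sum over a box with sides at most $L$, of size $\gg L^mP^{-\tau}\geq L^{m-2\tau}$, whose phase is
\[
(Mq)^e\sum_{e_i=e}\alpha_ig_i(\mathbf0,\bt)+\text{terms of lower degree}.
\]
The first alternative of Lemma~\ref{lem:birch} would bound this sum by $O(L^{m-4\tau+\ve})$. Hence there is $q'\ll P^{kd\theta}$ with
\[
\|q'(Mq)^e\alpha_i\|\ll P^{kd\theta+2d\eta_e-e}\qquad(e_i=e).
\]
The integer $q'(Mq)^e$ satisfies the claim for $e-1$.
\end{proof}

We can now fix $\Psi$. Choose an increasing function $K(k)\geq kd+2$ that is large enough for Lemma~\ref{lem:weyl}. We also require that any $k$ forms of degree at most $d$ in $K(k)$ variables have a non-trivial common zero over every $\QQ_p$. This is possible by Brauer's theorem, for which~\cite{Wo} gives bounds independent of $p$. Put $\Psi(k)=k(K(k)+3k)$.

\section{Solubility of the fibres of $\pi$}\label{sec:fibres}

\subsection{An asymptotic formula}
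We keep the notation of \S\ref{sec:weyl}, and put $E=\sum_{i\leq r}e_i$ and $\Delta_0=1/(2r+10)$. Say that $\g$ has \emph{property} (W) if there is $\kappa\in(r+1,r+2]$ such that, for all fixed $\mathcal B$, $M$ and $\Delta\geq\Delta_0$,
\[
S(\al)\ll P^{m-\kappa\Delta}\qquad(\al\notin\M(P^\Delta)),
\]
uniformly for $|\uu|\ll P$. The next result is essentially \cite[Proposition~I]{Sc}. We give the proof because we need uniformity in $\uu$ and in the right-hand side.

\begin{proposition}\label{prop:circle}
Suppose that $\g$ has property {\rm(W)}. Then there is $\ve>0$ such that, uniformly in $|\uu|\ll P$ and $\mathbf n\in\ZZ^r$, the number of $\vv\in\ZZ^m\cap P\mathcal B$ with $\vv\equiv\bb\bmod M$ and $\g(\uu,\vv)=\mathbf n$ is
\[
M^{-m}P^{m-E}\sigma_\infty\prod_p\sigma_p+O(P^{m-E-\ve}).
\]
Here $\sigma_p$ is the value at $\mathbf n$ of the continuous density of the image of Haar measure on $\ZZ_p^m$ under $\bt\mapsto\g(\uu,\bb+M\bt)$. Likewise $\sigma_\infty$ is the value at $(n_iP^{-e_i})$ of the continuous density of the image of Lebesgue measure on $\mathcal B$ under $\g(\uu/P,\cdot)$. Both $\sigma_\infty$ and $\prod_p\sigma_p$ are $O(1)$. For $p\nmid M$ we have $\sigma_p=1+O(p^{-1-\ve})$, with a constant depending only on $\g$.
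\end{proposition}

\begin{proof}
The set $\M(Q)$ has measure $O(Q^{r+1}P^{-E})$, and $\M(P^d)$ is the whole torus. Take a sufficiently fine partition $\Delta_0<\Delta_1<\cdots<\Delta_J=d$. The integral of $|S|$ outside $\M(P^{\Delta_0})$ is then
\[
\ll\sum_jP^{m-E+(r+1)\Delta_{j+1}-\kappa\Delta_j}\ll P^{m-E-\ve}.
\]

The set $\M(P^{\Delta_0})$ is the disjoint union of the boxes $\al=\ba/q+(\gamma_iP^{-e_i})$ with $|\ga|\leq P^{\Delta_0}/q$, taken over $q\leq P^{\Delta_0}$ and $\ba\bmod q$ with $\gcd(\ba,q)=1$. On such a box,
\[
S(\al)=(P/M)^mS_{\ba,q}I(\ga)+O(P^{m-1+\Delta_0}),
\]
where
\[
S_{\ba,q}=q^{-m}\sum_{\bt\bmod q}e\Bigl(\frac{\ba\cdot\g(\uu,\bb+M\bt)}q\Bigr),\qquad I(\ga)=\int_{\mathcal B}e(\ga\cdot\g(\uu/P,\vv))\,d\vv.
\]
The error contributes $O(P^{m-E-1+(r+2)\Delta_0})$, which is acceptable.

Fix $\kappa'\in(r+1,\kappa)$. We claim that, uniformly in $\uu$,
\begin{equation}\label{eq:decay}
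S_{\ba,q}\ll q^{-\kappa'},\qquad I(\ga)\ll(1+|\ga|)^{-\kappa'}.
\end{equation}
For the first bound, reduce $\uu$ modulo $q$. Apply (W) with $Mq$ in place of $P$, the box $(0,1]^m$ and $\Delta=\kappa'/\kappa$. For large $q$ the point $\ba/q$ is not in $\M((Mq)^\Delta)$, because $\Delta<1$ and all $e_i\geq2$.

For the second bound, let $|\ga|$ be large and put $P_1=|\ga|^{\kappa+2}$. Form the sum $S$ with parameter $P_1$, with $M=1$, with $\alpha_i=\gamma_iP_1^{-e_i}$, and with an integer vector nearest to $P_1\uu/P$ in place of $\uu$. This sum is $P_1^mI(\ga)+O(|\ga|P_1^{m-1})$. Also $\al\notin\M(P_1^\Delta)$ for $\Delta=\kappa'/(\kappa(\kappa+2))\geq\Delta_0$. So (W) gives the bound.

By~\eqref{eq:decay} we may extend the sum over $q$ and the integral over $\ga$ to infinity, with an error $O(P^{m-E+\Delta_0(r+1-\kappa')})$. The resulting singular series and singular integral converge absolutely and are bounded. The series factorises by the Chinese remainder theorem. Fourier inversion identifies its factors with the $\sigma_p$, and the integral with $\sigma_\infty$. If $p\nmid M$, then $\sigma_p$ is the same as for $M=1$, and~\eqref{eq:decay} gives $\sigma_p=1+O(p^{r-\kappa'})$.
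\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibres}}
Write $\x=(\uu,\vv)$, where $\uu$ consists of the linear members of $\f$, and let $\g$ consist of the other members. Then $m-E=n-D$.

If $\f$ is regular, Lemmas~\ref{lem:jac} and~\ref{lem:weyl} give (W) with $\kappa=r+2$. If $\f$ is a quadratic form, (W) holds with $\kappa=9/4$. Indeed, for $\Delta\leq1$ we use Lemma~\ref{lem:birch} with $\theta=19\Delta/20$, and for $\Delta>1$ the set $\M(P^\Delta)$ is the whole circle by Dirichlet's theorem. Part (2) now follows from Proposition~\ref{prop:circle}.

Part (1) is classical for quadratic forms. If $\f$ is regular, Lemma~\ref{lem:jac} provides a rational subspace of $\{\uu=\mathbf0\}$ of dimension $K(k)$ in which every non-zero point is good. It contains a non-trivial $p$-adic zero of $\g$, by our choice of $K(k)$.

For part (3), take $S$ so large that $\prod_{p\notin S}\sigma_p\geq\frac12$ whenever $M$ is composed of primes in $S$. Write $\x_\nu=(\uu_\nu,\vv_\nu)$. Choose a small box $\mathcal B$ about $\vv_\infty$, a product $M$ of high powers of the primes in $S$, and $\bb$ with $\vv_p\in\bb+M\ZZ_p^m$ for each $p\in S$. If $\uu/P$ is near $\uu_\infty$ and $\uu$ is near each $\uu_p$, then every point counted in Proposition~\ref{prop:circle} lies in $PU_\infty$ and in each $U_p$.

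Since $\x_\nu$ is good, the functions $\uu$ and $\g$, together with some $m-r$ of the $v_i$, are local coordinates at $\x_\nu$. The density $\sigma_\nu$ is therefore bounded below by a positive constant when its arguments lie in a small neighbourhood $V_\nu$ of $\f(\x_\nu)$. Proposition~\ref{prop:circle} completes the proof.\qed

\section{Counting solutions on the base}

For $V\subset\RR^k$ let $N_G(V,P)$ be the number of $\w\in\ZZ^k\cap P\cdot V$ with $G(\w)=0$. In this section $V$ is a neighbourhood of a point $\w^*=(\y^*,\z^*,\s^*)\in Y(\RR)$.

\begin{proposition}\label{prop:linear}
Suppose that $t\geq1$, that the $A_i$ have no non-constant common factor, and that $A_1(\y^*)\neq0$. Then $N_G(V,P)\gg P^{D-d}$.
\end{proposition}

As in~\cite{KR}, we control the greatest common divisor of the coefficients of a linear equation by Ekedahl's sieve~\cite{Ek}. We use Poonen's version \cite[Lemma~5.1]{Po}, which allows boxes whose sides tend to infinity at different rates. It states that for two coprime integer polynomials, the integer vectors at which both are divisible by some prime $p>p_0$ have upper density tending to $0$ as $p_0\to\infty$.

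\begin{proof}
If $G=s_1$, then $D=d$ and the point $0$ suffices. So assume that all $a_i\geq1$, and put $a=\max a_i\leq d/2$. Choose a small closed box $V'$ about $(\y^*,\z^*,s_2^*,\ldots,s_t^*)$. We arrange that $A_1\neq0$ on $V'$, and that solving $G=0$ for $s_1$ at a point of $V'$ gives a point of $V$.

Some integer combination of the $A_i$ is coprime to $A_1$, and we apply the sieve to this pair. For each fixed $p$, the density of the condition $p^j\mid A_1(\y)$ tends to $0$ as $j\to\infty$. Hence there is an integer $N\geq1$ with the following property. For large $P'$, at least half of the integer vectors $(\y',\z')$ in the projection of $P'\cdot V'$ satisfy
\begin{equation}\label{eq:gcd}
\gcd(A_1(\y'),\ldots,A_t(\y'))\mid N.
\end{equation}

Let $T$ be a large fixed multiple of $N$, and take $P'=P/T$. For each such $(\y',\z')$ we look for solutions with
\[
(\y,\z)=T\cdot(\y',\z'),\qquad s_i=T^{a-a_i}s_i'.
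\]
The equation $G=0$ becomes
\begin{equation}\label{eq:lin}
\sum_{i=1}^tA_i(\y')s_i'=-T^{d-a}G(\y',\z',\mathbf0).
\end{equation}
Membership of $P\cdot V'$ confines $s_i'$, for $i\geq2$, to an interval of length $\asymp T^{d-a}(P')^{d-a_i}$. On the other hand $|A_1(\y')|\ll(P')^{a_1}\leq(P')^{d-a_i}$. These implied constants do not depend on $T$. So for large $T$, each interval contains a complete set of residues modulo $A_1(\y')$.

Regard~\eqref{eq:lin} as a congruence modulo $A_1(\y')$ in $s_2',\ldots,s_t'$. It is soluble by~\eqref{eq:gcd}, so it holds for a proportion at least $|A_1(\y')|^{-1}\gg P^{-a_1}$ of the residue classes. Each solution determines an integer $s_1'$. The weights of the variables other than $s_1$ sum to $D-(d-a_1)$, and therefore
\[
N_G(V,P)\gg P^{D-(d-a_1)}P^{-a_1}=P^{D-d}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:quadratic}
Suppose that $\rho\geq5$ and $\z^*\neq\mathbf0$. Then $N_G(V,P)\gg P^{D-d}$.
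\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:fibres}(3) to $q(\z)=\sum c_jz_j^2$, with $P^{d/2}$ in place of $P$. At the real place use $\z^*$ and a small neighbourhood $U$ of it. At the finite places use good zeros of $q$. We obtain an integer $M$ and an open interval $I\ni q(\z^*)$ such that every multiple of $M$ in $P^dI$ equals $q(\z)$ for $\gg P^{(\rho-2)d/2}$ integer vectors $\z\in P^{d/2}U$.

The number $-G(\y,\mathbf0,\s)$ is such a multiple whenever $M$ divides $(\y,\s)$ and $P^{-1}\cdot(\y,\s)$ is close to $(\y^*,\s^*)$. There are $\gg P^{D-\rho d/2}$ such vectors, and the bound follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

In both theorems $\f$ has a non-linear member, so Theorem~\ref{thm:fibres} applies. The points that are not good form a cone. By Lemma~\ref{lem:jac} it meets $\{\uu=\mathbf0\}$ in codimension at least $K(k)$, and so it has codimension at least $K(k)$ in $\AA^n$. In particular $n\geq D+2$.

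Hence the set $Z^\circ$ of good smooth points of $Z$ is dense and open in $Z$. By the implicit function theorem, $Z^\circ(\QQ_\nu)$ is dense in $Z^\sm(\QQ_\nu)$ for each $\nu$. By the chain rule, $\pi(Z^\circ)\subset Y^\sm$.

\begin{lemma}\label{lem:transfer}
\begin{enumerate}
\item Let $\x_\nu\in Z^\circ(\QQ_\nu)$ for every $\nu$, with $\x_p\in\ZZ_p^n$ for all $p$. If $(\pi(\x_\nu))$ is in the closure of $Y(\QQ)$, then $([\x_\nu])$ is in the closure of $X^\sm(\QQ)$. In particular, weak approximation for $Y^\sm$ implies weak approximation for $X$.
\item Let $d$ be odd. If $Y^\sm$ satisfies weak approximation and has a point over every $\QQ_p$, then $X(\QQ)$ is Zariski dense.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a large finite set $S$ and small neighbourhoods $U_\nu$ of $\x_\nu$. Let $V_\nu$ be as in Theorem~\ref{thm:fibres}(3), with $V_p\subset\ZZ_p^k$. Choose $\w\in Y(\QQ)$ lying in $V_\nu$ for all $\nu\in S$. Its denominators are coprime to the primes in $S$. So there is a large integer $P$ that is divisible by these denominators and $p$-adically close to $1$ for each $p\in S$.

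Theorem~\ref{thm:fibres}(3) applies to $P\cdot\w$. It gives an integral zero $\x$ of $F$ with $\x/P\in U_\infty$ and $\x\in U_p$ for $p\in S$. This zero is smooth if $U_\infty$ is small.

(2) By Theorem~\ref{thm:fibres}(1), the good points of $\QQ_p^n$ map onto a neighbourhood of $\mathbf0$. Any point of $Y^\sm(\QQ_p)$ can be scaled into this neighbourhood, so $X^\sm(\QQ_p)\neq\emptyset$. A general real line meets $X$ in $d$ smooth points, at least one of which is real. By (1), $X^\sm(\QQ)$ is dense in the non-empty set $X^\sm(\RR)$, and hence is Zariski dense.
\end{proof}

The next lemma is a standard application of the fibration method; compare~\cite{CTSSD}.

\begin{lemma}\label{lem:quadric}
Let $Y'$ be a geometrically integral affine hypersurface $G'(\y,\z)=0$ over $\QQ$, of degree two in $\z$. Suppose that the quadratic part in $\z$ either has rank at least $5$ over $\QQ(\y)$, or is independent of $\y$ and has rank at least $3$. Then the smooth locus of $Y'$ satisfies weak approximation. In the first case it has a point over every $\QQ_p$.
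\end{lemma}

\begin{proof}
Let smooth local points $(\y_\nu,\z_\nu)$ be given. After a small perturbation, the quadratic part has its generic rank at $\y_\nu$, and $\nabla_\z G'\neq\mathbf0$ at $(\y_\nu,\z_\nu)$. Let $S\ni\infty$ be a finite set of places. In the second case we enlarge $S$ to contain the primes at which the non-degenerate part of the quadratic form is anisotropic.

Take a rational $\y$ close to $\y_\nu$ for $\nu\in S$. The geometrically integral quadric $G'(\y,\cdot)=0$ has a smooth point near $\z_\nu$ for each $\nu\in S$. For $p\notin S$ it has a smooth $\QQ_p$-point at infinity, and hence a smooth affine one. In the first case this last statement holds for all $p$. The Hasse principle and weak approximation for the smooth locus of a quadric finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $t\geq1$ we can solve $G=0$ for $s_1$, so $Y$ is $\QQ$-rational. If $t=0$ and $\rho\geq3$, then Lemma~\ref{lem:quadric} applies to $Y$. Now use Lemma~\ref{lem:transfer}.
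\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\phi$ be the member of $\f$ corresponding to $z_1$ if $\rho\geq5$, and let $\phi=A_1(\x)$ otherwise. As $\pi$ is dominant, $\phi$ is a non-zero form of degree less than $d$. It therefore does not vanish identically on $Z$. Choose $\x_\infty\in Z^\circ(\RR)$ with $[\x_\infty]\in\Omega$ and $\phi(\x_\infty)\neq0$. Choose a bounded neighbourhood $U_\infty\not\ni\mathbf0$ of $\x_\infty$ in which every zero of $F$ represents a point of $\Omega$.

Apply Theorem~\ref{thm:fibres}(3), using good zeros of $\f$ at the finite places. Each $V_p$ contains $\mathbf0$, so there is an integer $M\geq1$ with $M\cdot\ZZ^k\subset V_p$ for all $p\in S$. By Proposition~\ref{prop:linear} or~\ref{prop:quadratic}, there are $\gg P^{D-d}$ integral zeros $\w$ of $G$ in $(P/M)\cdot V_\infty$. For each of them, the fibre of $\pi$ over $M\cdot\w$ has $\gg P^{n-D}$ integer points in $PU_\infty$.

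By Theorem~\ref{thm:fibres}(2), the number of these points that are divisible by an integer $g$ is $O((P/g)^{n-D})$. Since $n-D\geq2$, there is a constant $g_0$ such that at least half of the points in each fibre have $\gcd(\x)\leq g_0$. Altogether we obtain $\gg P^{n-d}$ zeros of $F$ in $PU_\infty$, and each projective point arises from at most $2g_0$ of them. Take $P$ to be a small constant multiple of $B$.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}

We will show that the single form $F$ has property (W), with $l=0$ and in the original coordinates. Proposition~\ref{prop:circle} and M\"obius inversion then give~\eqref{eq:asymp}.

If $G=s_1$, this follows from Lemma~\ref{lem:weyl}. So assume that all $a_i\geq1$. In this section $i$ runs only over the indices with $a_i<d/2$, and $a=\max a_i\leq(d-1)/2$.

\begin{lemma}\label{lem:lct}
Let $1\leq Q\leq P^{1/2}$, and let $q\geq Q$ be an integer. Each of the following conditions holds for $O(P^nQ^{-3d})$ integer vectors $|\x|\ll P$:
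\[
\text{\rm(a)}\ \ |A_i(\x)|\leq P^{a_i}/Q\text{ for all }i;\qquad\text{\rm(b)}\ \ q\mid A_i(\x)\text{ for all }i.
\]
\end{lemma}

\begin{proof}
Let $\delta\geq\frac32d^2$ be the codimension of $W$. An ideal generated by forms of degree $a$ whose zero locus has codimension $\delta$ has log canonical threshold at least $\delta/a$; see~\cite[\S3]{dFEM}. Indeed, the threshold is attained at the origin and does not increase on restriction to a general linear subspace of dimension $\delta$. On that subspace the ideal has the same integral closure as the $a$-th power of the maximal ideal.

Apply this to the ideal generated by the elements of degree $a$ in $\mathfrak b=(A_i(\x))_i$. We see that the threshold of $\mathfrak b$ is at least $\delta/a>3d$. Fix $\lambda\in(3d,\delta/a)$.

Take a log resolution of $\mathfrak b$ over $\QQ$. Along its divisors, let $N_j$ and $n_j-1$ be the orders of vanishing of $\mathfrak b$ and of the Jacobian. Then $n_j-\lambda N_j>0$ for all $j$. By a change of variables, $\max_i|A_i(\x)|_\nu$ raised to the power $-\lambda$ is locally integrable over each $\QQ_\nu$.

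Its integral over $\ZZ_p^n$ is moreover bounded independently of $p$. To see this, compute it at a prime of good reduction as in Denef~\cite{De}. There are $O(p^{n-|J|})$ points modulo $p$ lying on exactly the divisors indexed by a set $J$, and each contributes
\[
p^{-n}\prod_{j\in J}\frac{p-1}{p^{n_j-\lambda N_j}-1}\ll p^{|J|-n}.
\]

In case (a), the unit cubes centred on the points in question lie in a set of volume $O(P^nQ^{-\lambda})$. This gives the bound.

In case (b), suppose first that all prime factors of $q$ are less than $Q$. Then $q$ has a divisor $q'$ with $Q\leq q'\leq Q^2\leq P$. By the $p$-adic bounds, the proportion of classes modulo $q'$ on which all the $A_i$ vanish is at most $C^{\omega(q')}(q')^{-\lambda}\ll Q^{-3d}$, for some constant $C$.

Suppose instead that $q$ has a prime factor $p\geq Q$. We may assume that $Q$ is large, so that the $A_i$ define a variety of codimension $\delta$ and bounded degree modulo $p$. The Schwartz--Zippel bound then gives $O(P^n\min(p,P)^{-\delta})=O(P^nQ^{-3d})$ points.
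\end{proof}

Let $S(\alpha)$ be the exponential sum attached to $F$. Let $\Delta\geq1/12$ and $\alpha\notin\M(P^\Delta)$. By Dirichlet's theorem we may assume that $\Delta\leq d/2$.

Split $S(\alpha)$ according to the values of the members of $\f$ of degree at most $d/2$. There are $O(P^{kd})$ parts. On each part the $A_i(\x)$ and $R'(\x)$ in~\eqref{eq:long} are constant. We detect the prescribed values by orthogonality. Each part is then an average of sums to which Lemma~\ref{lem:weyl} applies, and in which the coefficient of $H_i$ is $\alpha A_i(\x)$. Since $\tau=(k+2)d$, we obtain
\begin{equation}\label{eq:SE}
S(\alpha)\ll P^{n-2d}+\sum_{q_0\leq P^\eta}\#\mathcal E(q_0),
\end{equation}
where $\eta\leq1/100$ and
\[
\mathcal E(q_0)=\{\x\in\ZZ^n:|\x|\ll P,\ \|q_0\alpha A_i(\x)\|\leq P^{\eta+a_i-d}\text{ for all }i\}.
\]

Put $Q=P^{\Delta/d}$, so that $Q\leq P^{1/2}$ and $Q\leq P^{\Delta/3}$. The points of $W$ satisfy condition (a) of Lemma~\ref{lem:lct}. Now let $\x\in\mathcal E(q_0)\setminus W$, and let $m_i$ be the integer nearest to $q_0\alpha A_i(\x)$. Since $2a\leq d-1$,
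\[
m_iA_j(\x)-m_jA_i(\x)\ll P^{\eta-1}
\]
for all $i,j$, and so these integers vanish. Hence there is a reduced fraction $c/q$ with $m_i=cA_i(\x)/q$ for all $i$. Writing $\beta=q_0\alpha-c/q$, we have
\begin{equation}\label{eq:cq}
q\mid A_i(\x),\qquad|\beta A_i(\x)|\leq P^{\eta+a_i-d}\qquad\text{for all }i.
\end{equation}
In particular $q\ll P^a$ and $q|\beta|\leq P^{\eta+a-d}$. Two fractions with these properties satisfy $cq'-c'q\ll P^{\eta-1}$, and so coincide. Thus $q$ and $\beta$ do not depend on $\x$.

If $q\geq Q$, then every such $\x$ satisfies condition (b). If $q<Q$, then $q_0q\leq P^\Delta$. As $\alpha\notin\M(P^\Delta)$, we then have $q|\beta|>P^{\Delta-d}$, and~\eqref{eq:cq} yields
\[
|A_i(\x)|\leq P^{a_i+\eta-2\Delta/3}\leq P^{a_i}/Q.
\]
This is condition (a). In either case Lemma~\ref{lem:lct} gives $\#\mathcal E(q_0)\ll P^{n-3\Delta}$. By~\eqref{eq:SE},
\[
S(\alpha)\ll P^{n+\eta-3\Delta}\leq P^{n-5\Delta/2}.
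\]
So $F$ has property (W) with $\kappa=5/2$.\qed

\section{Proof of Theorem~\ref{thm:45}}

\subsection{Quartic forms}
For a smooth geometrically rational variety, the unramified Brauer group is finite modulo constants, and (BM) is a birational invariant. We use two known results.

First, Ch\^atelet surfaces $z_1^2-cz_2^2=R(y)$, with $R$ a separable quartic polynomial, satisfy (BM). This is due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite[Theorem~8.11]{CTSSD}.

Second, let $V\to\PP^1_\QQ$ be a dominant morphism from a smooth proper geometrically integral variety, with rationally connected geometric generic fibre. Suppose that each fibre over a closed point of $\AA^1$ contains a geometrically integral open subset, and that all but finitely many fibres over rational points satisfy (BM). Then $V$ satisfies (BM). This goes back to Harari~\cite{Ha}, and is a special case of \cite[Theorem~1.6]{HW}.

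\begin{lemma}\label{lem:chatelet}
Let $c\in\QQ^*$, and let $R\in\QQ[y_1,\ldots,y_j]$ have degree four in $y_j$, with constant leading coefficient. Then the smooth locus of $z_1^2-cz_2^2=R(\y)$ satisfies {\rm(BM)}.
\end{lemma}

\begin{proof}
If $c$ is a square the variety is rational, so assume that it is not. We use induction on $j$. For $j=1$ and $R$ separable we have a Ch\^atelet surface. If $R$ is inseparable, removing square factors leaves a quadric surface or the product of a conic and a line.

For $j>1$, project to the $y_1$-line. The geometric generic fibre is rational. Every fibre over $\AA^1$ is geometrically integral, since $R$ never specialises to zero. These properties give the required geometric hypotheses for a smooth compactification of the smooth locus over $\PP^1$. The fibres over rational points satisfy (BM) by induction, and the lemma follows.
\end{proof}

Let $d=4$. The variables $\y$ in~\eqref{eq:G} correspond to linear forms. The case $t=0$, $\rho\leq1$ is excluded by hypothesis, so by Theorem~\ref{thm:A} we may assume that $t=0$ and $\rho=2$. As $G$ is irreducible over $\CC$, we have $R\neq0$. After a linear change of $\y$, Lemma~\ref{lem:chatelet} shows that $Y^\sm$ satisfies (BM).

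Take a point of $\prod_\nu X^\sm(\QQ_\nu)$ orthogonal to $\Br_{\rm nr}(X^\sm)$. Lift it to points $\x_\nu\in Z^\sm(\QQ_\nu)$, integral at the finite places. The function field of $Z$ is purely transcendental over that of $X$, so $(\x_\nu)$ is orthogonal to $\Br_{\rm nr}(Z^\sm)$.

Choose finitely many classes generating $\Br_{\rm nr}(Y^\sm)$ modulo constants. Their pullbacks under $\pi$ are unramified, and evaluate to locally constant functions. We may therefore move each $\x_\nu$ slightly into $Z^\circ(\QQ_\nu)$ without changing these values. Then $(\pi(\x_\nu))$ is orthogonal to $\Br_{\rm nr}(Y^\sm)$, and so lies in the closure of $Y(\QQ)$. Lemma~\ref{lem:transfer}(1) proves part (1).

For the last assertion of the theorem, suppose that $F=cQ^2+R(\ell_1,\ldots,\ell_{k_0})$ and $n\geq k_0+2$. Choose independent vectors $\ba,\bb$ on which all the $\ell_i$ vanish. The linear vector field $(\partial_{\ba}Q)\partial_{\bb}-(\partial_{\bb}Q)\partial_{\ba}$ annihilates $F$. If it is zero, then $\partial_{\ba}F=0$ and $X$ is a cone. In either case $X$ has infinitely many projective automorphisms.

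\subsection{Quintic forms}
Let $d=5$. By Theorem~\ref{thm:A} we may assume that $t=0$, so that all members of $\f$ are linear or quadratic. We now write $\y$ for the variables of weight $1$ and $\z$ for those of weight $2$. Then
\[
G=\z^TL(\y)\z+\sum_jC_j(\y)z_j+R(\y),
\]
where $L$ is a symmetric matrix of linear forms. After a linear change of $\z$, we may suppose that $G$ involves only $z_1,\ldots,z_\mu$, and that no non-zero vector in $\QQ^\mu$ is a direction along which $G$ is constant. Our hypothesis gives $\mu\geq5$.

If $L$ has rank at least $5$ over $\QQ(\y)$, then Lemmas~\ref{lem:quadric} and~\ref{lem:transfer} give the result.

Otherwise its rank $\varrho$ is less than $\mu$, and we argue as in \cite[Lemma~3]{Wa} and \cite[Lemma~2.5]{KR}. Choose a rational $\y_0$ at which $L$ has rank $\varrho$. Choose coordinates in which $L(\y_0)$ is diagonal, with non-zero entries $\lambda_1,\ldots,\lambda_\varrho$ in the first $\varrho$ places. The principal minor of $L(\y_0+\ve\y)$ on the indices $1,\ldots,\varrho,\mu$ vanishes identically, and it equals
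\[
\ve\lambda_1\cdots\lambda_\varrho L_{\mu\mu}(\y)+O(\ve^2).
\]
Hence $L_{\mu\mu}=0$, and $G$ has degree exactly one in $z_\mu$. So $Y$ is $\QQ$-rational, and Lemma~\ref{lem:transfer} completes the proof.\qed

\end{document}
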